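\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\NN{{\mathbb N}}
\def\QQ{{\mathbb Q}}
\def\Fq{{\mathbb F}_q}
\def\mm{{\mathsf m}}
\def\nn{{\mathsf n}}
\def\he{\mathscr{H}}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\asc}{asc}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}

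\title[Hessenberg varieties over local fields]{Counting points on Hessenberg varieties over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Abreu, Nigro and Ram expressed the number of points on a Hessenberg variety over a finite field as a Hall scalar product with a chromatic quasisymmetric function. We extend their formula to flags of lattices over any nonarchimedean local field, for every periodic Hessenberg function and every operator. This yields closed formulas for the associated orbital integrals on $\mathfrak{gl}_n$, with no tameness assumption, and shows that they are polynomials with nonnegative integer coefficients in the size of the residue field.
\end{abstract}
\maketitle

\section{Affine Hessenberg varieties}
Fix a nonarchimedean local field $K$, of any characteristic, with ring of integers $O$, uniformizer $\varpi$ and residue field $\Fq$. Its valuation $v$, normalized by $v(\varpi)=1$, is extended to all algebraic extensions. A \emph{flag} in $K^n$ is a chain of lattices $(L_i)_{i\in\ZZ}$ with $L_i/L_{i-1}\cong\Fq$ and $\varpi L_i=L_{i-n}$. Put $[n]=\{1,\dots,n\}$, and call a map $f:\ZZ\to\ZZ$ \emph{periodic} if $f(i+n)=f(i)+n$. An \emph{affine Hessenberg function} is a weakly increasing periodic map $\mm$ with $\mm(i)\ge i$ for all $i$. For an operator $T$ on $K^n$, the points of the \emph{affine Hessenberg variety} form the set
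\[
\he(\mm,T):=\{\text{flags } L_\bullet : TL_i\subseteq L_{\mm(i)}\text{ for all } i\in\ZZ\}.
\]
The inequality $\mm(i)\ge i$ is only a normalization, since $\he(\mm,T)=\he(\mm+n,\varpi^{-1}T)$.

Suppose that $T$ is \emph{integral}, meaning that it preserves a lattice. Then $\he(\mm,T)$ is the disjoint union, over the $T$-stable lattices $M$, of the sets
\[
\he(\mm,T;M):=\{L_\bullet\in\he(\mm,T): O[T]L_n=M\}.
\]
Let $\bar T$ be the operator induced on $M/\varpi M$. When $\mm(n)=n$ we have $L_n=M$, and $\he(\mm,T;M)$ is the set of $\Fq$-points of the classical Hessenberg variety \cite{DPS} of $\bar T$. Every classical Hessenberg variety of an operator on $\Fq^n$ arises in this way.

The main theorem of Abreu, Nigro and Ram \cite[Thm.~1.1]{ANR} says that, for $\mm(n)=n$, this set has
\begin{equation}\label{eq:anr}
\langle F_{\bar T}(x),\omega X_{G(\mm)}(x;q)\rangle
\end{equation}
elements. Here $F_{\bar T}$ enumerates the invariant flags of $\bar T$, and $X_{G(\mm)}$ is the chromatic quasisymmetric function \cite{SW} of the indifference graph of $\mm$. Their formula has since been used to count matrices with prescribed support in a conjugacy class \cite{Ram26}; see also \cite{MRS}. A geometric form of the reduction to invariant flags appears in \cite[\S5.29.2]{CMI}, and related cohomological results in other Lie types are proved in \cite{PS,BHL}.

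One motivation given in \cite{ANR} is the computation of orbital integrals, which are counts of lattices. Goresky, Kottwitz and MacPherson \cite{GKM} reduced such counts for equivalued elements to finite-dimensional Hessenberg varieties. Kivinen and Tsai \cite{KT}, building on Waldspurger \cite{Wal}, counted the chains of stable lattices of every tamely ramified regular semisimple operator. Without tameness, Yun \cite{Yun} obtained upper and lower bounds for the number of stable lattices. Our aim is to prove \eqref{eq:anr} for lattices, without restricting $\mm$, $T$ or $K$.

We use the notation of \cite{Mac} for symmetric functions, and write $[k]_t=1+t+\dots+t^{k-1}$. Define $\rho_k=\rho_k(x;t)$ by
\begin{equation}\label{eq:rho}
[k]_t\,h_k=\sum_{j=1}^k\rho_j\,h_{k-j}\qquad(k\ge1),
\end{equation}
and put $\rho_\lambda=\prod_i\rho_{\lambda_i}$. Let $w$ be a periodic permutation of $\ZZ$ of finite order, with cycle type $\lambda(w)$ on $\ZZ/n\ZZ$. List each cycle of $w$ on $\ZZ$ as $i,w(i),w^2(i),\dots$, starting from its least element, and arrange the cycles by increasing least element. Let $\inv_\mm(w)$ count the pairs $(i,j)$ with $i\in[n]$ and $i<j\le\mm(i)$ such that $j$ precedes $i$ in this doubly infinite word. Write $w\le\mm$ if $w(i)\le\mm(i)$ for all $i$, and form the finite sum
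\[
Y_\mm(x;t):=\sum_{\substack{w\le\mm\\ w\text{ of finite order}}}t^{\inv_\mm(w)}\rho_{\lambda(w)}(x;t).
\]
For instance, $n=2$ and $\mm(1)=\mm(2)=4$ give $Y_\mm=\rho_1^2+(2+t)\rho_2$.

\begin{theorem}\label{thm:main}
For every affine Hessenberg function $\mm$, every operator $T$ on $K^n$ and every $T$-stable lattice $M$,
\[
|\he(\mm,T;M)|=\langle F_{\bar T}(x),Y_\mm(x;q)\rangle.
\]
\end{theorem}

If $\mm(n)=n$, then $Y_\mm=\omega X_{G(\mm)}$ by a theorem of Abreu and Nigro \cite{AN}, on which our definition of $Y_\mm$ is modelled. Thus \eqref{eq:anr} is the case $\mm(n)=n$ of Theorem~\ref{thm:main}. Operators that preserve no lattice are covered by Theorem~\ref{thm:all}.

Now let the characteristic polynomial of $T$ be a product $P_1\cdots P_l$ of distinct irreducible polynomials, possibly inseparable. Then $K[T]$ is a product of $l$ fields. Let $\Gamma\cong\ZZ^l$ be the group generated by one uniformizer from each; it acts freely on lattices. For suitable measures, $|\he(\mm,T)/\Gamma|$ is the orbital integral at $T$ of the indicator function of $\{S:SL_i\subseteq L_{\mm(i)}\text{ for all }i\}$, where $L_\bullet$ is a fixed flag. In Section~\ref{sec:gf} we attach to $P_j$ a \emph{type} $\tau_j$, which is a finite list of slopes and residue degrees, and an explicit symmetric function $G_{\tau_j}(x;t)$.

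\begin{theorem}\label{thm:orbital}
Let $T$ be as above, and let $R=\sum_{i<j}v(\operatorname{Res}(P_i,P_j))$.
\begin{enumerate}
\item If $T$ is integral, then
\[
|\he(\mm,T)/\Gamma|=q^R\Big\langle\prod_{j=1}^lG_{\tau_j}(x;q),\,Y_\mm(x;q)\Big\rangle.
\]
\item Whether or not $T$ is integral, $|\he(\mm,T)/\Gamma|$ is the value at $q$ of the polynomial \eqref{eq:poly}. This polynomial depends only on $\mm$, $R$ and the types, and its coefficients are nonnegative integers.
\end{enumerate}
\end{theorem}

For tamely ramified $T$ and those $\mm$ that describe chains of stable lattices, the first formula is that of \cite{KT}, up to normalization. To our knowledge it is new for wildly ramified operators of general rank, even as a count of stable lattices. The second assertion has no counterpart for general reductive groups, by the example of Bernstein and Kazhdan in the appendix to \cite{KL}.

The proof is elementary, and uses neither \eqref{eq:anr} nor the modular law on which \eqref{eq:anr} rests. We sort flags by the invariant lattices they generate, cut each class into Schubert cells, and solve the equations on a cell one degree at a time. The last step adapts the paving arguments of \cite{LS,GKM,Tym}. We carry it out with digit expansions, so that it also applies over orders that are not discrete valuation rings. This is what allows wild ramification.

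Section~\ref{sec:gf} introduces the generating functions attached to an operator. Section~\ref{sec:main} proves a counting formula for every rational slope and derives the theorems above. The Appendix supplies a combinatorial formula for the operators from which $G_\tau$ is built.

\section{Invariant lattice generating functions}\label{sec:gf}
Let $S$ be an operator on a $k$-dimensional space $V$ over a field with $Q$ elements. For a composition $\alpha$ of $k$, let $\fl_\alpha(S)$ count the chains of invariant subspaces with successive quotients of dimensions $\alpha_1,\alpha_2,\dots$. Following Ram \cite{Ram}, put $F_S=\sum_{\lambda\vdash k}\fl_\lambda(S)m_\lambda$. If the primary components of $S$ belong to irreducible polynomials of degrees $d_i$ and have partitions $\lambda^i$, then $F_S$ is the value at $t=Q$ of $\prod_ip_{d_i}[\tilde H_{\lambda^i}(x;t)]$; see \cite[Prop.~2.3]{ANR}. Here $\tilde H_\lambda$ is the modified Hall--Littlewood function, and $p_d[\,\cdot\,]$ raises $t$ and every $x_i$ to the power $d$.

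The Hall algebra is commutative \cite[Ch.~II]{Mac}, so $\langle F_S,h_\alpha\rangle=\fl_\alpha(S)$ for all compositions $\alpha$. By linearity,
\begin{equation}\label{eq:hall}
\langle F_S,fg\rangle=\sum_{U\text{ invariant}}\langle F_{S|U},f\rangle\,\langle F_{S|V/U},g\rangle .
\end{equation}
Let $c=(c_1,\dots,c_n)$ be a weak composition of $k$. A \emph{marked flag of type $c$} is a chain of invariant subspaces $0=U_0\subseteq\dots\subseteq U_n=V$ with $\dim U_i/U_{i-1}=c_i$, together with a line in each nonzero $U_i/U_{i-1}$ that generates it under $S$.

\begin{lemma}\label{lem:hall}
\begin{enumerate}
\item There are $\langle F_S,\prod_{c_i>0}\rho_{c_i}(x;Q)\rangle$ marked flags of type $c$.
\item If $S$ is nilpotent, there are $Q^{-\sum_i\binom{\lambda_i}2}\langle F_S,e_\lambda\rangle$ chains with $\dim U_i/U_{i-1}=\lambda_i$ and $SU_i\subseteq U_{i-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
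By \eqref{eq:hall} we may assume that there is a single part, and we use induction on $k$. For (1), sort the $[k]_Q$ lines of $V$ by the invariant subspace they generate. The resulting recursion is the pairing of \eqref{eq:rho} with $F_S$. For (2), compare in the same way the identities
\[
\sum_j(-1)^je_jh_{k-j}=0,\qquad \sum_{U\subseteq\ker S}(-1)^{\dim U}Q^{\binom{\dim U}2}=0.\qedhere
\]
\end{proof}

We shall count lattices in two situations. In both, $E$ is a finite-dimensional $K$-vector space, $A$ is a local ring acting on $E$, and $\xi,\eta$ are commuting operators.
\begin{itemize}
\item[(I)] $A=O$, $\xi=\varpi$, and $\eta=T$ is any operator on $E$.
\item[(II)] $E$ is a field, $A$ is an $O$-order in $E$, the nonzero elements $\xi,\eta$ generate the maximal ideal of $A$, and $\varpi\in\xi A$.
\end{itemize}
A \emph{lattice} now means a finitely generated $A$-submodule spanning $E$. Let $\kappa$ be the residue field of $A$, and let $Q=|\kappa|$. In (II) the ring $A/\xi A$ has prime characteristic, so it contains $\kappa$ and is generated over $\kappa$ by $\eta$. In both situations, therefore, $L/\xi L$ is a $\kappa$-vector space for every lattice $L$.

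Write a rational number $s$ in lowest terms as $a/b$ with $b>0$. Take the integers $\alpha,\beta$ with $\alpha b+\beta a=1$ and $0\le\beta<b$. Assuming that $\eta$ is invertible when $s\ne0$, put
\begin{equation}\label{eq:pizeta}
\pi=\xi^\alpha\eta^\beta,\quad \zeta=\xi^{-a}\eta^b,\qquad\text{so that}\qquad \xi=\pi^b\zeta^{-\beta},\quad \eta=\pi^a\zeta^\alpha .
\end{equation}
For $s=0$ this gives $\pi=\xi$ and $\zeta=\eta$. In (II) we always take $s=v(\eta)/v(\xi)>0$.

\begin{definition}
A lattice $M$ is \emph{$s$-adapted} if it is stable under $\pi$ and $\zeta$, and if moreover $\zeta M=M$ when $s\neq0$. We write $\bar\zeta$ for the operator induced on the $\kappa$-vector space $\bar M=M/\pi M$.
\end{definition}

\begin{example}\label{ex:model}
Let $S$ be an invertible operator on $\Fq^k$ whose characteristic polynomial is a product of distinct irreducibles of degrees $\mu_1,\mu_2,\dots$. Such an $S$ exists for each $\mu\vdash k$ when $q$ is large, and $F_S=p_\mu$. On $M=\Fq[[\pi]]^k$ put $\zeta=S$, and define $\xi$ and $T=\eta$ by \eqref{eq:pizeta}. We are in situation (I) over $O=\Fq[[\xi]]$, and $M$ is $s$-adapted. The ring $O[\pi,\zeta]=\prod_j\mathbb F_{q^{\mu_j}}[[\pi]]$ is the maximal order of $K[T]$, so the $s$-adapted lattices form one $\Gamma$-orbit. Eigenvalues of $T$ from different factors give different residues of $\zeta$, so their difference has valuation $s$. Hence $v(\operatorname{Res}(P_i,P_j))=ab\mu_i\mu_j$.
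\end{example}

The next invariant is a variant of the higher Newton polygons of \cite{GMN}.

\begin{definition}\label{def:type}
Let $T$ have irreducible characteristic polynomial, and let $E=K[T]$. Start from $A_0=O$, $\xi_0=\varpi$, $\eta_0=T$ and $s_0=\min(0,v(T))$. Given $A_i,\xi_i,\eta_i,s_i$, form $\pi,\zeta$ by \eqref{eq:pizeta}, and put
\[
A_{i+1}=A_i[\pi,\zeta],\qquad \xi_{i+1}=\pi,\qquad d_i=[\kappa_{i+1}:\kappa_i],
\]
where $\kappa_i$ is the residue field of $A_i$. If $\xi_{i+1}$ generates the maximal ideal of $A_{i+1}$, stop. Otherwise choose $\eta_{i+1}$ so that $\xi_{i+1},\eta_{i+1}$ generate it, and put $s_{i+1}=v(\eta_{i+1})/v(\xi_{i+1})$. The resulting list $\tau=(s_0,d_0,\dots,s_u,d_u)$ is a \emph{type} of $T$.
\end{definition}

The element $\eta_{i+1}$ exists because $A_{i+1}/\pi A_{i+1}$ is generated over $\kappa_i$ by $\zeta$. Any choice may be used, and for $i\ge1$ the triple $(A_i,\xi_i,\eta_i)$ is in situation (II). The process ends. Indeed, an increasing chain of orders stabilizes, and if $A_{i+1}=A_i$ with $i\geq1$, then $\pi$ generates the maximal ideal by \eqref{eq:pizeta}.

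For a sequence $D=(D_1,\dots,D_n)$ of nonnegative integers, let $|D|$ be its sum and let $h_{[D]}=\prod_{j\ge0}h_{\#\{i:D_i=j\}}$. For $s=a/b\ge0$ let $\varphi_s$ be the $\ZZ[t]$-linear operator on symmetric functions determined by $\varphi_s(1)=1$ and
\begin{equation}\label{eq:phi}
\varphi_s(h_k)=\sum_{\substack{0=D_1\le\dots\le D_{bk}\\ D_i\le(i-1)s}}t^{|D|}h_{[D]},\qquad
\varphi_s(fg)=t^{ab\deg f\deg g}\varphi_s(f)\varphi_s(g),
\end{equation}
for homogeneous $f,g$. Up to normalization, these are the operators used in \cite{KT}. Regarding $p_d$ as the operator $f\mapsto p_d[f]$, define
\[
G_\tau(x;t):=p_{d_0}\circ\varphi_{s_1}\circ p_{d_1}\circ\dots\circ\varphi_{s_u}\circ p_{d_u}(h_1).
\]

\begin{proposition}\label{prop:gf}
Let $T$ have irreducible characteristic polynomial and type $\tau$. Then $\sum_MF_{\bar\zeta}=G_\tau(x;q)$, where $M$ runs over the $s_0$-adapted lattices modulo $\Gamma$.
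\end{proposition}

The proof is in Section~\ref{sec:main}. For integral $T$ with squarefree characteristic polynomial, we call
\[
G_T:=\sum_{M}F_{\bar T}\qquad(M\text{ a $T$-stable lattice modulo }\Gamma)
\]
the \emph{invariant lattice generating function} of $T$.

\begin{example}
Let $K=\QQ_2$ and $T=\sqrt[4]{12}$, which is wildly ramified. Put $\sqrt3=T^2/2$ and $y=(\sqrt3-1)/T$. Since $y^2-1=2(1-\sqrt3)/\sqrt3$, we have $v(y-1)=3/4$. We may take the pairs $(\xi_i,\eta_i)$ for $i=1,2,3$ to be $(2,T)$, $(T,\sqrt3-1)$ and $(T,y-1)$. Every $d_i$ is $1$, and
\[
G_\tau=\varphi_{1/2}\varphi_1\varphi_{3/2}(h_1)=h_4+t\,h_3h_1+(t^2+t^3+t^4)h_2^2 .
\]
Pairing with $h_4$ at $t=2$ shows that $T$ has $31$ stable lattices modulo $\Gamma$.
\end{example}

\section{The main result}\label{sec:main}
We first extend $Y_\mm$ to every slope $s=a/b$. Let $n=bk$, and let $\mm$ be any weakly increasing periodic map. A periodic permutation $w$ \emph{has slope $s$} if, for some $j\ge1$, we have $w^j(i)=i-jsn$ for all $i$. Its cycles on $\ZZ/n\ZZ$ then have lengths divisible by $b$. Dividing these lengths by $b$ gives a partition $\lambda(w)$ of $k$.

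Define a strictly increasing map $\theta:\ZZ\to\ZZ$ by $\theta(i+ln)=i+lbn$ for $i\in[n]$ and $l\in\ZZ$. For $w$ of slope $s$, put
\[
r(i)=\min_{j\in\ZZ}\big(\theta(w^j(i))+jan\big).
\]
The expression being minimized repeats when $j$ increases by the length of the cycle of $i$ modulo $n$. Its values within one such period are distinct modulo $n$. We have $r(i)\le\theta(i)$ and $r(w(i))=r(i)-an$. Call $i$ a \emph{root} if $r(i)=\theta(i)$. Each cycle on $\ZZ/n\ZZ$ thus contains exactly one class of roots.

Put $\deg i=(r(i),h)$, where $h\ge0$ is least such that $w^{-h}(i)$ is a root. Order $\ZZ^2$ lexicographically, let $\epsilon=(-an,1)$, and define
\begin{align*}
\wt_\mm(w)={}&\#\{(i,j)\in[n]\times\ZZ: j>i,\ \deg j<\deg i\}\\
&-\#\{(i,j)\in[n]\times\ZZ: j>\mm(i),\ \deg j<\deg i+\epsilon\},\\
Y^s_\mm(x;t)={}&\sum_{w\le\mm\text{ of slope }s}t^{\wt_\mm(w)}\rho_{\lambda(w)}(x;t).
\end{align*}
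The sum is finite because $\sum_{i\in[n]}w(i)$ is fixed by the slope. If $s=0$, the roots are the least elements of the cycles, and $\deg$ orders $\ZZ$ as in the word of the introduction. If also $\mm(i)\geq i$, then $\wt_\mm=\inv_\mm$ and $Y^0_\mm=Y_\mm$.

For $\iota\in[n]$, let $bc_\iota$ be the length of the cycle of $\iota$ modulo $n$ if $\iota$ is a root, and let $c_\iota=0$ otherwise. This gives a weak composition $c(w)$ of $k$. For any weak composition $c=(c_1,\dots,c_n)$ of $k$, put
\[
\Delta_c=\{(\iota-n(lb+ha),\,h): \iota\in[n],\ l\in\ZZ,\ 0\le h<bc_\iota\}.
\]
As an ordered set, $\Delta_c$ is isomorphic to $\ZZ$.

\begin{lemma}\label{lem:bij}
The map $w\mapsto\deg$ identifies the permutations of slope $s$ satisfying $c(w)=c$ with the bijections $\delta=(\delta_1,\delta_2):\ZZ\to\Delta_c$ such that
\begin{equation}\label{eq:delta}
\delta(i+n)=\delta(i)+(bn,0),\qquad \delta_1(i)\le\theta(i),\qquad \delta(\iota)=(\iota,0)\ \text{ if } c_\iota>0 .
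\end{equation}
\end{lemma}
\begin{proof}
Each integer is uniquely of the form $w^h(\iota)-ln$ with $\iota\in[n]$ and $0\le h<bc_\iota$. Its degree is $(\iota-n(lb+ha),h)$, so $\deg$ is such a bijection. Conversely, given $\delta$, we are forced to define $w$ by
\[
\delta(w(i))=\big(\delta_1(i)-an,\ (\delta_2(i)+1)\bmod bc_\iota\big),\qquad \iota\equiv\delta_1(i)\pmod n.
\]
Then $w^{bc_\iota}(i)=i-ac_\iota n$, so $w$ has slope $s$. Moreover $\theta(w^j(i))+jan\ge\delta_1(i)$, with equality when $\delta_2(w^j(i))=0$. Hence $r=\delta_1$, the roots are the zeros of $\delta_2$, and $\deg=\delta$.
\end{proof}

Fix $w\le\mm$ of slope $s$. Let $V$ be the $\kappa$-vector space with basis $(u_i)_{i\in\ZZ}$, graded by giving $u_i$ degree $\deg i$. Let $\mathfrak g_\gamma$ be the space of endomorphisms of degree $\gamma\in\ZZ^2$ that commute with $u_i\mapsto u_{i+n}$. Define $N\in\mathfrak g_\epsilon$ by $Nu_i=0$ if $w(i)$ is a root, and $Nu_i=u_{w(i)}$ otherwise. For $\gamma>0$ put
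\begin{align*}
\mathfrak u_\gamma&=\{\phi\in\mathfrak g_{-\gamma}:\phi u_i\in\operatorname{span}(u_j:j>i)\text{ for all }i\},\\
\mathfrak h_\gamma&=\{\phi\in\mathfrak g_{\epsilon-\gamma}:\phi u_i\in\operatorname{span}(u_j:j\le\mm(i))\text{ for all }i\}.
\end{align*}
Thus $\wt_\mm(w)=\sum_{\gamma>0}\big(\dim\mathfrak u_\gamma-\dim(\mathfrak g_{\epsilon-\gamma}/\mathfrak h_\gamma)\big)$.

\begin{lemma}\label{lem:onto}
For each $\gamma>0$, the map $\mathfrak u_\gamma\to\mathfrak g_{\epsilon-\gamma}/\mathfrak h_\gamma$ given by $\phi\mapsto[N,\phi]$ is surjective. In particular, $\wt_\mm(w)\geq0$.
\end{lemma}
\begin{proof}
If $\phi\in\mathfrak g_{-\gamma}$ sends each $u_i$ into $\operatorname{span}(u_j:j\le i)$, then $[N,\phi]\in\mathfrak h_\gamma$ because $w\le\mm$. It therefore suffices to prove that $[N,\mathfrak g_{-\gamma}]+\mathfrak h_\gamma=\mathfrak g_{\epsilon-\gamma}$.

The trace of a product, taken over one period, pairs opposite degrees perfectly. Let $\psi\in\mathfrak g_{\gamma-\epsilon}$ be orthogonal to $[N,\mathfrak g_{-\gamma}]+\mathfrak h_\gamma$. Then $\psi$ commutes with $N$. Suppose that $\iota$ is a root and that $\psi u_\iota$ is a nonzero multiple of $u_i$. Orthogonality to $\mathfrak h_\gamma$ gives $\iota>\mm(i)\ge w(i)$. On the other hand, $\deg i+\epsilon>\deg\iota$ gives
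\[
\theta(w(i))\ge r(w(i))=r(i)-an\ge r(\iota)=\theta(\iota),
\]
so $w(i)\ge\iota$. This contradiction shows that $\psi$ kills $u_\iota$ for every root $\iota$. These vectors generate $V$ under $N$, so $\psi=0$.
\end{proof}

In situation (I) or (II), a \emph{flag} is a chain of lattices with $L_i/L_{i-1}\cong\kappa$ and $\xi L_i=L_{i-n}$.

\begin{theorem}\label{thm:slope}
Let $M$ be $s$-adapted, let $k=\dim_\kappa\bar M$ and $n=bk$, and let $\mm$ be weakly increasing and periodic. In situation (II), assume that $\mm(i)<i$ for all $i$. If $\bar\zeta$ is singular, assume that $\mm(i)\ge i$ for all $i$. Then the number of flags satisfying $A[\pi,\zeta]L_n=M$ and $\eta L_i\subseteq L_{\mm(i)}$ for all $i$ is
\[
\langle F_{\bar\zeta}(x),Y^s_\mm(x;Q)\rangle.
\]
\end{theorem}

Theorem~\ref{thm:main} is the case $s=0$.

\begin{proof}
\emph{Step 1: marked flags.} By Nakayama's lemma, $A[\pi,\zeta]L_n=M$ means that $L_n\subseteq M$ and that its image generates $\bar M$ under $\bar\zeta$. Such a flag determines a marked flag in $\bar M$. The subspace $U_i$ is generated by the image of $L_i$, and the marked line is the image of $L_i$ in $U_i/U_{i-1}$.

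Fix a marked flag, of type $c$ say. By Lemma~\ref{lem:hall}(1), it suffices to show that it comes from exactly $\sum_wQ^{\wt_\mm(w)}$ flags with $\eta L_i\subseteq L_{\mm(i)}$. The sum is over the $w\le\mm$ of slope $s$ with $c(w)=c$.

\smallskip
\emph{Step 2: degrees and digits.} Let $M_i\subseteq M$ be the preimage of $U_i$ for $0\le i\le n$, and extend by $M_{r-n}=\pi M_r$. Then $\xi M_r=M_{r-bn}$ and $\eta M_r\subseteq M_{r-an}$, with equality if $\bar\zeta$ is invertible. When $c_\iota>0$, lift a generator of the marked line to $f_{(\iota,0)}\in M_\iota$. Put
\[
f_\delta=\xi^l\eta^hf_{(\iota,0)}\qquad\text{for }\delta=(\iota-n(lb+ha),h)\in\Delta_c .
\]
The $f_\delta$ with a given first coordinate $r$ are the vectors $\xi^{l_0}\eta^{h_0}\zeta^jf_{(\iota,0)}$, $0\le j<c_\iota$, for fixed $l_0$ and $0\le h_0<b$. They therefore give a basis of $M_r/M_{r-1}$.

For $y\in M_r\setminus M_{r-1}$, let $\deg y$ be the largest $\delta$ that occurs when its class is written in this basis. Put $\deg0=-\infty$. We have $\eta f_\delta=f_{\delta+\epsilon}$ unless $h=bc_\iota-1$. In that case $\eta f_\delta\in M_{r-an}$ has degree less than $\delta+\epsilon$. Thus $\deg\eta y\le\deg y+\epsilon$ for all $y$.

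Fix a set of \emph{digits}, that is, of representatives for $\kappa$ in $A$, containing $0$. Suppose we are given one vector of each degree in $\Delta_c$. Removing leading terms successively writes every element of $E$ as a convergent sum of digit multiples of these vectors. The expansion is unique, because distinct digits differ by a unit.

\smallskip
\emph{Step 3: the position of a flag.} For any flag, choose $y_i^0\in L_i\setminus L_{i-1}$ of least degree, and call that degree $\delta(i)$. By minimality the $\delta(i)$ are distinct. The elements of $L_i$ are exactly the digit sums in the $y_j^0$ with $j\le i$. Hence $\delta$ is a bijection onto $\Delta_c$, and the degrees occurring in $L_i$ are the $\delta(j)$ with $j\le i$.

The flag determines our marked flag if and only if $L_i\subseteq M_{\theta(i)}$ for all $i$ and $L_\iota$ contains a vector of degree $(\iota,0)$ whenever $c_\iota>0$. This is equivalent to \eqref{eq:delta}. By Lemma~\ref{lem:bij}, $\delta$ is then the degree function of a unique $w$, which we call the \emph{position} of the flag.

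We claim that $\eta L_i\subseteq L_{\mm(i)}$ forces $w(i)\le\mm(i)$. There are three cases.
\begin{itemize}
\item If $w(i)$ is not a root, then $\eta y_i^0\in L_{\mm(i)}$ has degree $\deg w(i)$, which gives the claim.
\item If $w(i)$ is a root and $\bar\zeta$ is invertible, then $\eta y_i^0\notin M_{r(i)-an-1}=M_{\theta(w(i))-1}$. Since $\eta y_i^0\in M_{\theta(\mm(i))}$, the claim follows.
\item If $w(i)$ is a root and $\bar\zeta$ is singular, then $s=0$ and $w(i)\le i\le\mm(i)$.
\end{itemize}

\smallskip
\emph{Step 4: coordinates.} Fix $w\le\mm$ with $c(w)=c$, and write $f_i=f_{\deg i}$. For a flag in position $w$, expand $f_i$ in the vectors $y_j^0$ $(j\le i)$ and $-f_j$ $(j>i)$. This shows that $L_i$ contains exactly one vector
\begin{equation}\label{eq:normal}
y_i=f_i+\sum_{j>i,\ \deg j<\deg i}\sigma_{ij}f_j
\end{equation}
with digits $\sigma_{ij}$. By uniqueness, $\sigma_{i+n,j+n}=\sigma_{ij}$. The $y_j$ with $j\leq i$ generate $L_i$.

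Now let $\sigma$ be any family of digits with this periodicity. Define $y_i$ by \eqref{eq:normal}, and let $\eta y_i=\sum_j\chi_{ij}y_j$ be the digit expansion. We claim that $\sigma$ comes from a flag in position $w$ with $\eta L_i\subseteq L_{\mm(i)}$ if and only if
\begin{equation}\label{eq:system}
\chi_{ij}=0\qquad\text{for all } j>\mm(i).
\end{equation}
Necessity is clear. Conversely, assume \eqref{eq:system} and put $L_i=\sum_{j\le i}Ay_j$. As $\xi y_j=y_{j-n}$, this module is finitely generated, and hence closed. Therefore $\eta L_i\subseteq L_{\mm(i)}$. The maximal ideal of $A$ sends $L_i$ into $L_{i-1}$; in (II) this uses $\mm(i)<i$. So $L_i$ consists of the digit sums in the $y_j$ with $j\le i$. By uniqueness of expansions, $L_\bullet$ is a flag in position $w$.

\smallskip
\emph{Step 5: counting solutions.} We have $\chi_{ij}=0$ if $\deg j>\deg i+\epsilon$, and $\deg j=\deg i+\epsilon$ is possible only for $j=w(i)\leq \mm(i)$. Up to periodicity, the unknowns $\sigma_{ij}$ and the remaining equations \eqref{eq:system} are thus indexed by the two sets in the definition of $\wt_\mm(w)$. Give $\sigma_{ij}$ the \emph{level} $\deg i-\deg j$, and give $\chi_{ij}$ the level $\deg i+\epsilon-\deg j$.

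Identify the associated graded space of $E$ with $V$ by $f_i\mapsto u_i$, so that $\eta$ induces $N$. Suppose that $\sigma$ and $\sigma'$ agree at all levels below $\gamma>0$. Their difference at level $\gamma$ is an element $\phi\in\mathfrak u_\gamma$. The vector $y_i'-y_i$ has degree at most $\deg i-\gamma$, and its component in that degree is $\phi u_i$. Now
\[
\sum_j(\chi'_{ij}-\chi_{ij})y_j'=\eta(y_i'-y_i)-\sum_j\chi_{ij}(y_j'-y_j).
\]
The right side has degree at most $\deg i+\epsilon-\gamma$, and its component in that degree is $(N\phi-\phi N)u_i$. Hence $\chi$ and $\chi'$ agree below level $\gamma$, and their residues at level $\gamma$ differ by $[N,\phi]$.

It follows that the equations of level $\gamma$ involve no unknown of higher level. Once the lower unknowns are fixed, they form an affine-linear system over $\kappa$ whose linear part is the surjection of Lemma~\ref{lem:onto}. Solving the finitely many levels in increasing order gives exactly $Q^{\wt_\mm(w)}$ solutions.
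\end{proof}

To combine different slopes we use parabolic descent, in the following standard form.

\begin{lemma}\label{lem:descent}
Let $K^n=E'\oplus E''$ and $T=T'\oplus T''$, where the characteristic polynomials of $T'$ and $T''$ have a nonzero resultant of valuation $R$. Let $\mm$ be an affine Hessenberg function of any period $l$. Consider weakly increasing chains of $O$-lattices with $\varpi L_i=L_{i-l}$ and $TL_i\subseteq L_{\mm(i)}$. Such a chain in $K^n$ induces one in $E'$ by intersection and one in $E''$ by projection. Each pair $(L'_\bullet,L''_\bullet)$ arises from exactly $q^{R+e}$ chains, where, with $\len$ denoting length,
\[
e=\sum_{i=1}^l\len(L''_i/L''_{i-1})\,\len(L'_{\mm(i)}/L'_i).
\]
\end{lemma}
\begin{proof}
In $\Hom(E'',E')$, let $\mathfrak b$ be the lattice of maps sending each $L_i''$ into $L_i'$. Let $\mathfrak h$ be the lattice of maps sending each $L_i''$ into $L'_{\mm(i)}$. Choose a basis of $E''$ compatible with $L''_\bullet$. Evaluation on this basis gives $[\mathfrak h:\mathfrak b]=q^e$. Lifting it shows that the periodic chains inducing $(L'_\bullet,L''_\bullet)$ are the $(1+u)(L'_\bullet\oplus L''_\bullet)$, for $u\in\Hom(E'',E')/\mathfrak b$. The condition involving $T$ reads $T'u-uT''\in\mathfrak h$. The determinant of $u\mapsto T'u-uT''$ has valuation $R$, which gives the count.
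\end{proof}

Taking $\mm(i)=i$ and all periods $l$, we obtain
\begin{equation}\label{eq:product}
G_T=q^R\prod_jG_{T_j}
\end{equation}
for integral $T$ as in Theorem~\ref{thm:orbital}, where $T_j$ is the summand belonging to $P_j$.

For nonempty subsets $I,J\subseteq\ZZ$ invariant under translation by $n$, put
\[
\asc_\mm(I,J)=\#\{(i,j)\in(I\cap[n])\times J: i<j\le\mm(i)\}.
\]
The \emph{size} of $I$ is $n'=|I\cap[n]|$. Identify $I$ with $\ZZ$ by the increasing bijection sending $I\cap[n]$ to $[n']$. The map $i\mapsto\max\{j\in I:j\le\mm(i)\}$ then becomes an affine Hessenberg function $\mm|I$.

An arbitrary operator $T$ gives a decomposition $K^n=\bigoplus_{s\le0}E^s$. Its eigenvalues on $E^s$ have valuation $s$ if $s<0$, and are integral if $s=0$. Put $n_s=\dim E^s$, and form $\pi_s,\zeta_s$ on $E^s$ by \eqref{eq:pizeta}. For a flag $L_\bullet$, let $L^s_i$ be the projection to $E^s$ of $L_i\cap\bigoplus_{s'\le s}E^{s'}$. The operators $\pi_s,\zeta_s$ have integral eigenvalues, and those of $\zeta_s$ are units if $s<0$. Hence $O[\pi_s,\zeta_s]L_n^s$ is an $s$-adapted lattice.

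\begin{theorem}\label{thm:all}
Let $T$ be any operator on $K^n$, let $\mm$ be an affine Hessenberg function, and fix $s$-adapted lattices $M^s\subseteq E^s$. The number of $L_\bullet\in\he(\mm,T)$ with $O[\pi_s,\zeta_s]L_n^s=M^s$ for all $s$ is
\[
\sum_{(I_s)}q^{\sum_{s<s'}(s\,n_sn_{s'}+\asc_\mm(I_{s'},I_s))}\prod_s\langle F_{\bar\zeta_s}(x),Y^s_{\mm|I_s}(x;q)\rangle .
\]
Here $s,s'$ run over the slopes that occur, and $(I_s)$ runs over the decompositions of $\ZZ$ into subsets of sizes $n_s$ invariant under translation by $n$.
\end{theorem}
\begin{proof}
Sort the flags by the sets $I_s=\{i:L^s_i\ne L^s_{i-1}\}$. For $s<s'$, the resultant attached to $E^s$ and $E^{s'}$ has valuation $s\,n_sn_{s'}$. Apply Lemma~\ref{lem:descent} repeatedly, and then Theorem~\ref{thm:slope} to each $E^s$.
\end{proof}

We turn to Theorem~\ref{thm:orbital}. For $\lambda\vdash n$, divide $[n]$ into consecutive blocks of sizes $\lambda_1,\lambda_2,\dots$. Let $\nn_\lambda$ be the periodic map equal to $\lambda_1+\dots+\lambda_{j-1}$ on the $j$th block, and let $[\lambda]_t!=\prod_j[\lambda_j]_t!$. For $s=a/b>0$, define a $\QQ(t)$-linear map $\psi_s$, sending degree $k$ to degree $bk$, by
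\[
\langle\psi_s(f),e_\lambda\rangle=\frac{t^{\sum_j\binom{\lambda_j}2}}{[\lambda]_t!}\,\langle f,Y^s_{\nn_\lambda}(x;t)\rangle .
\]

\begin{corollary}\label{cor:psi}
Let $s>0$, and let $M$ be $s$-adapted, in situation (I) or (II). Then
\[
\sum_LF_{\eta|L/\xi L}=\psi_s(F_{\bar\zeta})\big|_{t=Q},
\]
where $L$ runs over the $\eta$-stable lattices with $A[\pi,\zeta]L=M$.
\end{corollary}
\begin{proof}
Since $s>0$, the operator $\eta$ is nilpotent on $L/\xi L$. By Lemma~\ref{lem:hall}(2), the number of flags with $L_n=L$ and $\eta L_i\subseteq L_{\nn_\lambda(i)}$ is
\[
[\lambda]_Q!\,Q^{-\sum_j\binom{\lambda_j}2}\langle F_{\eta|L/\xi L},e_\lambda\rangle.
\]
As $\nn_\lambda(i)<i$, Theorem~\ref{thm:slope} evaluates the sum of these numbers over $L$. They are positive for $\lambda=(1^n)$, so there are only finitely many $L$. The two sides of the assertion therefore have the same scalar product with every $e_\lambda$.
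\end{proof}

In the Appendix we prove that $\psi_s=\varphi_s$, using only the results established so far.

\begin{proof}[Proof of Proposition \ref{prop:gf}]
Use the notation of Definition~\ref{def:type}. Let $B_i$ be the sum of $F_{\bar\zeta}$ over the $A_{i+1}$-lattices $M$ modulo $\Gamma$, with $\pi,\zeta$ formed at stage $i$. Its monomial coefficients count chains of $A_{i+1}$-lattices from $\xi_{i+1}M$ to $M$, according to the dimensions of the quotients over $\kappa_i$. Let $C_{i+1}$ count the same chains according to dimensions over $\kappa_{i+1}$. Then
\[
B_i(x)=C_{i+1}(x_1^{d_i},x_2^{d_i},\dots).
\]
For $1\le i\le u$, sort the $A_i$-lattices $L$ by $M=A_{i+1}L$. Corollary~\ref{cor:psi} in situation (II) gives
\[
C_i=\varphi_{s_i}(B_i)\big|_{t=q^{d_0\cdots d_{i-1}}}.
\]
Finally, $A_{u+1}$ is a discrete valuation ring with uniformizer $\xi_{u+1}$, so $C_{u+1}=h_1$. These relations give $B_0=G_\tau(x;q)$.
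\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orbital}]
For integral $T$, summing Theorem~\ref{thm:main} over $M$ modulo $\Gamma$ gives $|\he(\mm,T)/\Gamma|=\langle G_T,Y_\mm(x;q)\rangle$. Part (1) now follows from \eqref{eq:product} and Proposition~\ref{prop:gf}.

In general, let $s(j)$ be the first entry of $\tau_j$. By Lemma~\ref{lem:descent}, Theorem~\ref{thm:slope} and Proposition~\ref{prop:gf}, the number $|\he(\mm,T)/\Gamma|$ is the value at $t=q$ of
\begin{equation}\label{eq:poly}
\sum_{(I_1,\dots,I_l)}t^{R+\sum_{i<j}\asc_\mm(I_j,I_i)}\prod_{j=1}^l\big\langle G_{\tau_j}(x;t),Y^{s(j)}_{\mm|I_j}(x;t)\big\rangle .
\end{equation}
The sum is over decompositions of $\ZZ$ as in Theorem~\ref{thm:all}, with $I_j$ of size $\deg P_j$. This size is determined by $\tau_j$, as it equals the degree of $G_{\tau_j}$ times the denominator of $s(j)$. Each scalar product in \eqref{eq:poly} lies in $\ZZ[t]$. To see that it lies in $\NN[t]$, we expand $G_\tau$ in power sums.

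Let $s>0$. Rescaling $\varphi_s$ by $t^{-ab\binom k2}$ in degree $k$ gives a ring homomorphism $\tilde\varphi$. Cut each sequence in \eqref{eq:phi} before every index $i$ with $D_i=(i-1)s$. This gives $\sum_k\tilde\varphi(h_k)z^k=1/(1-B(z))$, where $B$ has coefficients in $\NN[t^{\pm1}][h_1,h_2,\dots]$. Taking logarithmic derivatives,
\[
\sum_{k\ge1}\tilde\varphi(p_k)z^k=\frac{zB'(z)}{1-B(z)} .
\]
Each $h_j$ is a nonnegative combination of the $p_\mu$. Therefore $\varphi_s$ preserves the cone of $\QQ_{\ge0}[t]$-combinations of the $p_\mu$. So does $p_d$, and hence $G_\tau$ lies in this cone.

It remains to consider $\langle p_\mu,Y^s_\mm\rangle$ for $s\le0$. Lemma~\ref{lem:hall}(1), applied to an operator with irreducible characteristic polynomial, shows that $\langle p_k,\rho_\lambda\rangle$ is $[k]_t$ for $\lambda=(k)$ and zero otherwise. Thus $\langle p_k,Y^s_\mm\rangle\in\NN[t]$. Next count $\he(\mm,T)/\Gamma$ for the operator of Example~\ref{ex:model}, first directly by Theorem~\ref{thm:slope} and then through Lemma~\ref{lem:descent}. For all large prime powers $t$, and hence identically, we get
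\[
\langle p_\mu,Y^s_\mm\rangle=\sum_{(I_j)}t^{\sum_{i<j}(ab\mu_i\mu_j+\asc_\mm(I_j,I_i))}\prod_j\langle p_{\mu_j},Y^s_{\mm|I_j}\rangle ,
\]
where $I_j$ has size $b\mu_j$. The right side has nonnegative coefficients.

The scalar products in \eqref{eq:poly} therefore lie in $\NN[t]$. If a product of them is nonzero, it is nonzero at $q$. The corresponding power of $q$ in front of it is then a number of chains, by Lemma~\ref{lem:descent}, so its exponent is nonnegative. This proves (2).
\end{proof}

The positivity argument uses the sum over all lattices. We have not proved positivity for a single lattice.

\begin{problem}
Does $\langle\prod_ip_{d_i}[\tilde H_{\lambda^i}(x;t)],Y_\mm(x;t)\rangle$ lie in $\NN[t]$ for every affine Hessenberg function $\mm$?
\end{problem}

\section{Appendix. Combinatorial formula for the slope operators}
We identify the operator $\psi_s$ of Corollary~\ref{cor:psi} with the Dyck path operator \eqref{eq:phi}. Together with that corollary, this reproves the Dyck path formula of \cite{KT}. The method is to sort all integral matrices by Newton polygon, in the spirit of \cite{Wal}.

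\begin{theorem}\label{thm:dyck}
For every $s>0$ we have $\psi_s=\varphi_s$.
\end{theorem}

Let $\psi_0$ be the identity, which equals $\varphi_0$. Give $\GL_n(K)$ the Haar measure $dT$ for which $\GL_n(O)$ has volume $1$. For a multiset $\nu$ of $n$ nonnegative rational numbers, put
\[
\Psi_\nu=\int F_{\bar T}\,dT,
\]
the integral being over the matrices with entries in $O$ whose eigenvalues have valuations $\nu$. We consider only those $\nu$ in which the multiplicity $n_s$ of each $s=a/b$ is a multiple $bk_s$ of $b$. Let $|\nu|$ be the sum of the entries of $\nu$.

\begin{lemma}\label{lem:newton}
We have $\Psi_\nu=q^{\sum_{s<s'}s'n_sn_{s'}}\prod_s\psi_s(h_{k_s})\big|_{t=q}$.
\end{lemma}
\begin{proof}
First let $\nu$ have a single slope $s=a/b$, with $n=bk$. The group $\GL_n(K)$ is transitive on lattices $L$. It is also transitive on the chains $C_\bullet$ with $\len(C_i/C_{i-1})=k$ and $\varpi C_i=C_{i-b}$. For $T$ with eigenvalue valuations $\nu$, the rule $C_i=\pi^{-i}M$ matches the $s$-adapted lattices with the chains satisfying $TC_i=C_{i-a}$. Let $f(L,C)$ be the integral of $F_{T|L/\varpi L}$ over the $T$ such that
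\[
TL\subseteq L,\qquad TC_i=C_{i-a}\ \text{ for all } i,\qquad O[\pi,\zeta]L=C_0 .
\]
This function is invariant under $\GL_n(K)$. Grouping pairs $(L,C)$ into orbits and using unimodularity, we get
\[
\Psi_\nu=\frac{\sum_Cf(L,C)}{\vol\operatorname{Stab}(L)}=\frac{\sum_Lf(L,C)}{\vol\operatorname{Stab}(C)} .
\]
The $T$ with $TC_i=C_{i-a}$ form a coset of $\operatorname{Stab}(C)$. By Corollary~\ref{cor:psi}, or trivially if $s=0$, the right side is the mean of $\psi_s(F_{\bar\zeta})$ over this coset. On it, $\bar\zeta$ is a composite of $b$ independent uniformly distributed isomorphisms, so it is uniform in $\GL_k(\Fq)$. By Burnside's lemma, each $\fl_\lambda(\bar\zeta)$ has mean $1$. Thus $F_{\bar\zeta}$ has mean $h_k$, and $\Psi_\nu=\psi_s(h_k)$ at $t=q$.

Now let $\nu=\nu'\sqcup\nu''$, of sizes $n'$ and $n''$, with every entry of $\nu'$ smaller than every entry of $\nu''$. Each $T$ in the integral preserves a unique direct summand of $O^n$ on which its eigenvalues have valuations $\nu'$. Parametrize $T$ by this summand and by a block matrix $\left(\begin{smallmatrix}T'&Z\\0&T''\end{smallmatrix}\right)$ over $O$.

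For additive Haar measures, the Jacobian is the absolute value of the resultant, namely $q^{-|\nu'|n''}$. The Grassmannian of summands has volume $g_n/(g_{n'}g_{n''})$, where $g_n=\prod_{i=1}^n(1-q^{-i})$. Moreover $dT$ is $q^{n|\nu|}/g_n$ times additive measure.

The mean of $F_{\bar T}$ over $Z$ is $F_{\bar T'}F_{\bar T''}$. Indeed, fix invariant chains for $\bar T'$ and $\bar T''$. As in Lemma~\ref{lem:descent}, the chains of subspaces inducing them are indexed by maps $u$ modulo a subspace $\mathfrak b$. Each is invariant exactly when $\bar Z+\bar T'u-u\bar T''\in\mathfrak b$, so on average one of them is invariant. Altogether,
\[
\Psi_\nu=q^{n|\nu|-n'|\nu'|-n''|\nu''|-n''|\nu'|}\,\Psi_{\nu'}\Psi_{\nu''}=q^{n'|\nu''|}\,\Psi_{\nu'}\Psi_{\nu''}.
\]
The lemma follows by induction on the number of slopes.
\end{proof}

The enumeration of permutations in the next proof is a version of the juggling count of Ehrenborg and Readdy \cite{ER}.

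\begin{lemma}\label{lem:total}
For $n\ge1$ and $d\ge0$,
\[
\sum_{|\nu|=d}\Psi_\nu=\sum_{0=D_1\le\dots\le D_n\le d}q^{|D|}h_{[D]} .
\]
\end{lemma}
\begin{proof}
Fix $\lambda\vdash n$, and let $\mm$ be the periodic map equal to $\lambda_1+\dots+\lambda_j$ on the $j$th block of $[n]$. For a periodic permutation $w$, put $d(w)=\frac1n\sum_{i\in[n]}(i-w(i))$. Let $\ell(w)$ count the pairs $i<j$ with $i\in[n]$ and $w(i)>w(j)$.

Let $H$ be the lattice of matrices sending $L_i$ into $L_{\mm(i)}$, for the standard flag $L_\bullet$. Its nonsingular elements form the union of the Iwahori double cosets of the $w\le\mm$. The double coset of $w$ contains $q^{\ell(w)}$ single cosets, and its determinants have valuation $d(w)$. Hence the coefficient of $m_\lambda$ on the left is
\begin{equation}\label{eq:coef}
\frac1{[\lambda]_q!}\sum_{w\le\mm,\ d(w)=d}q^{\ell(w)} .
\end{equation}

For $w\le\mm$, the set $J_i=\{j\le\mm(i):w^{-1}(j)\ge i\}$ contains $w(i)$ and has $\mm(i)-i+d(w)+1$ elements. Let $c_i$ of these be larger than $w(i)$, and let $c_i'$ be smaller. Then $\ell(w)=\sum_{i\in[n]}c'_i$. We have $c_i'=0$ for $i=w^{-1}(\min J_1)$, so
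\[
d(w)=\max_i\,(c_i-\mm(i)+i).
\]

The code $(c_1,\dots,c_n)$ determines $w$. To see this, follow the number of elements of $J_i$ that exceed a given $j$. It is $\mm(i)-j$ at the first $i$ with $\mm(i)\geq j$. Its later values are determined by the code, and $w^{-1}(j)$ is the first $i$ at which it equals $c_i$.

Every code in $\NN^n$ occurs. Indeed, the double coset of $w$ occupies the fraction
\[
(1-q^{-1})^n\,q^{\ell(w)-nd(w)-\sum_i(\mm(i)-i)}=(1-q^{-1})^n\,q^{-(c_1+\dots+c_n)}
\]
of the additive volume of $H$, and these fractions sum to $1$.

Consequently, for fixed $d(w)=d$, the vector $c'$ runs once through all integer vectors with $0\le c_i'\le\mm(i)-i+d$ and $\min_ic_i'=0$. So \eqref{eq:coef} equals
\[
\frac{\prod_i[\mm(i)-i+d+1]_q-q^n\prod_i[\mm(i)-i+d]_q}{[\lambda]_q!}=h_\lambda(1,q,\dots,q^d)-h_\lambda(q,\dots,q^d).
\]
By the Cauchy identity, this is the coefficient of $m_\lambda$ on the right.
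\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dyck}]
For the operator of Example~\ref{ex:model}, Corollary~\ref{cor:psi} gives $G_T=\psi_s(p_\mu)$ at $t=q$. By \eqref{eq:product},
\[
\psi_s(p_\mu)=t^{ab\sum_{i<j}\mu_i\mu_j}\prod_j\psi_s(p_{\mu_j})
\]
for all large prime powers $t$, and hence identically. So $\psi_s$ obeys the product rule in \eqref{eq:phi}, and it remains to compare $\psi_s$ and $\varphi_s$ on $h_k$.

Given $0=D_1\le\dots\le D_n\le d$, take the upper concave envelope of the points $(i-1,D_i)$ and $(n,d)$. Cut $D$ at the vertices of the envelope, and subtract from each piece its first entry. The piece under an edge of slope $s$ and width $n_s$ becomes a sequence occurring in $\varphi_s(h_{k_s})$, and this procedure is reversible. The entry subtracted from that piece is $\sum_{s'>s}s'n_{s'}$. The sequence $D$ increases strictly at each cut, so $h_{[D]}$ factors over the pieces. Therefore
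\[
\sum_{0=D_1\le\dots\le D_n\le d}t^{|D|}h_{[D]}=\sum_{|\nu|=d}t^{\sum_{s<s'}s'n_sn_{s'}}\prod_s\varphi_s(h_{k_s}).
\]
By Lemmas~\ref{lem:newton} and~\ref{lem:total}, the same identity holds with $\psi_s$ in place of $\varphi_s$. Exactly one $\nu$ in the sum has a single slope, namely $d/n$, and every other $\nu$ has all $n_s<n$. Induction on $n=bk$ gives $\psi_s(h_k)=\varphi_s(h_k)$.
\end{proof}

\end{document}
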